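\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{lemmaA}{Lemma}[section]

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Sp}{\mathbf S_p}
\newcommand{\T}{\mathbf T}
\newcommand{\R}{\mathbf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\Sh}{\mathrm{Sh}}
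\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\xr}{\xrightarrow}

\begin{document}

\title{Universal Poincar\'e Duality in Non-Archimedean Analytic Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Poincar\'e Duality for smooth proper rigid-analytic spaces in the category obtained from sheaves of spectra by inverting the projective line, and hence in every cohomology theory represented there. The ground field is arbitrary. We assume no homotopy invariance, orientation, \'etale descent, K\"unneth formula or projectivity, and the result extends to all smooth partially proper morphisms. As applications, we lift Zavyalov's mod-$p$ duality theorem from $\F_p$ to the $p$-complete sphere spectrum, and we prove duality for arbitrary $\Q_p$-local systems on smooth partially proper $p$-adic spaces.
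\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical overview}

A closed manifold satisfies a form of Poincar\'e Duality in singular cohomology, in $K$-theory, and in cobordism. Atiyah showed that these statements have a common source.

\begin{thm}(\cite{At})\label{thm:atiyah}
Let $X$ be a closed smooth manifold. Then its suspension spectrum is dualizable, with dual the Thom spectrum $X^{-T_X}$.
\end{thm}

Over a non-archimedean field $K$, Berkovich \cite{Ber} and Huber \cite{Hub} proved duality for \'etale cohomology with coefficients prime to the residue characteristic. Theories of this kind, in which the disc is contractible, are governed by rigid-analytic motives \cite{AGV, Sch3}. The $p$-adic \'etale theories are different, since the disc has non-zero $\mathrm H^1$ with $\F_p$-coefficients. The basic result for them answers a question of Scholze \cite{Sch1}. It was announced by Gabber, and proved by Zavyalov and independently by Mann \cite{Mann}.

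\begin{thm}(\cite[Theorem 1.1.4]{Z1})\label{thm:source}
Suppose that $K$ has mixed characteristic $(0,p)$, and let $C$ be its completed algebraic closure. For a smooth proper rigid $K$-space $X$ of pure dimension $d$, cup product and the trace map give perfect pairings
\[
\mathrm H^i(X_C,\F_p)\otimes \mathrm H^{2d-i}(X_C,\F_p(d))\to \F_p .
\]
\end{thm}

This theorem has been extended to one class of coefficients at a time. Li--Reinecke--Zavyalov \cite{LRZ} treat Zariski-constructible complexes and all proper morphisms, and Pignon-Ywanne \cite{PY} treats certain non-proper spaces. For $\Q_p$-local systems, or on general non-proper spaces, one has to dualize cohomology as a sheaf on perfectoid spaces and not as a group. In this form, duality for $\Q_p$-local systems is due to Ansch\"utz--Le Bras--Mann \cite{ALBM} for smooth proper morphisms and to Li--Nizio{\l}--Reinecke--Zavyalov \cite{LNRZ} for singular proper spaces. On smooth partially proper spaces it is known for the constant sheaf $\Q_p$, over the completed algebraic closure of a discretely valued field, by Colmez--Gilles--Nizio{\l} \cite{CGN} and by \cite{ALBM}. Both proofs descend a duality from the Fargues--Fontaine curve, and the descent uses the Hyodo--Kato comparison theorem.

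For schemes, there is an analogue of Theorem~\ref{thm:atiyah} that needs no homotopy invariance. Annala--Hoyois--Iwasa \cite{AHI} proved it for smooth projective schemes, using Tang's Gysin map \cite{Tang}, and Zhang \cite{Zh} extended it to smooth proper schemes. These results do not cover rigid spaces, which need not even be bimeromorphic to algebraic ones.

We prove the analytic statement. We use Berkovich spaces, so \emph{smooth} below corresponds to smooth and partially proper in rigid geometry. For a space $S$, let $\Sh(S)$ be the category of sheaves of spectra on smooth $S$-spaces, for the topology of open coverings. A smooth morphism $f\colon X\to S$ defines an object $M_S(X)$. We put
\[
\T=\fib\big(M_S(\PP^1_S)\to M_S(S)\big),\qquad \MS(S)=\Sh(S)[\T^{-1}].
\]
Thus an object of $\MS(S)$ is a cohomology theory that has descent for open coverings and coherent suspension isomorphisms with respect to $\PP^1$; see \cite{AI}. We write $f_\sharp$ for the left adjoint of $f^*$, and $f_!$ for the direct image with compact supports. The Thom object of a vector bundle $V$ is $\Th(V)=\cofib(M(\PP(V))\to M(\PP(V\oplus\cO)))$.

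\begin{thm}(Theorem~\ref{thm:main})\label{thm:intro-main}
Let $K$ be a non-archimedean field of any characteristic, and let $f\colon X\to S$ be a smooth morphism of $K$-analytic spaces with relative tangent bundle $T_f$. Then $\Th(T_f)$ is invertible, and there is a canonical isomorphism
\[
f_\sharp F\simeq f_!\big(\Th(T_f)\otimes F\big),\qquad F\in\MS(X).
\]
If $f$ is proper, then $M_S(X)$ is dualizable in $\MS(S)$, with dual $f_\sharp\big(\Th(T_f)^{-1}\big)$.
\end{thm}

Beyond descent, the only relation imposed on $\MS$ is invertibility of $\T$. The statement itself forces this relation, because the fiber of $\Th(T_{\PP^1})$ at a rational point is $\T$.

The proof is axiomatic, and it also applies to $v$-sheaves. Let $K$ have mixed characteristic $(0,p)$, and let $\cA$ be one of the $v$-sheaves $\Z/p^n\Z$, $\Z_p$, $\Q_p$. We call a complex $F$ of $\cA$-modules on $Y_v$ \emph{$\PP^1$-local} if the first Chern class gives an isomorphism $F\oplus F(-1)[-2]\simeq \R\pi_*\pi^*F$, where $\pi\colon\PP^1_Y\to Y$ is the projection.

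\begin{thm}(Theorem~\ref{thm:v} and Corollary~\ref{cor:p-adic})\label{thm:intro-v}
Let $f\colon X\to S$ be smooth of pure relative dimension $d$. For all $\PP^1$-local complexes $F$ on $X_v$ and $G$ on $S_v$, there is a canonical isomorphism
\[
\R f_*\R\uHom\big(F,f^*G(d)[2d]\big)\simeq \R\uHom(\R f_!F,G).
\]
In particular, every $\Q_p$-local system $\mathbf L$ on $X$ satisfies
\[
\R f_*\mathbf L^\vee(d)[2d]\simeq\R\uHom(\R f_!\mathbf L,\Q_p).
\]
\end{thm}

The last formula needs no properness, no lattice in $\mathbf L$, and no discretely valued subfield. The hypothesis on $G$ is essentially the conclusion for $X=\PP^1_S$ and $F=\cA$.

For proper $X$ we also obtain a refinement of Theorem~\ref{thm:source} which involves only global cohomology. Here $\Sp$ is the $p$-complete sphere spectrum, and $\Sp^{T_X}$ is its twist by the tangent bundle.

\begin{thm}(Theorem~\ref{thm:sphere})\label{thm:intro-sphere}
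Let $X$ be a smooth proper rigid $C$-space. Then $\R\Gamma(X,\Sp)$ is a perfect $\Sp$-module, and there is a perfect pairing
\[
\R\Gamma(X,\Sp)\otimes_{\Sp}\R\Gamma(X,\Sp^{T_X})\to\Sp .
\]
\end{thm}

\begin{rmk}
We do not treat singular morphisms or spaces with boundary, so the singular cases of \cite{LRZ, LNRZ} are not recovered. Theorems~\ref{thm:intro-main} and~\ref{thm:intro-v} use no finiteness theorem. Scholze's finiteness theorem enters only when we deduce Theorems~\ref{thm:source} and~\ref{thm:intro-sphere}.
\end{rmk}

\subsection{Main steps of the proof}

The usual proofs start from a global trace map, or from an embedding of $X$ into a standard space. We use neither. We first prove duality for arbitrary objects with compact support in affine space, and then reduce to that case by cutting an object into pieces with small support.

\begin{enumerate}\itemsep0.4em
\item (Section~\ref{sec:coeff}) Invertibility of $\T$ splits every object with a $\Gm$-action into a positive part, a part of weight zero, and a negative part. This replaces homotopy invariance. It is modelled on Bass's fundamental theorem and on the contraction arguments of \cite{Br}. It implies the blow-up formula, which is an axiom in \cite{AHI, Tang}. We claim no novelty for that implication; a related statement over schemes is \cite[Theorem 19.1]{CMS}.

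\item (Section~\ref{sec:gysin}) We construct a Gysin map by deformation to the normal cone. It is an analytic counterpart of Tang's map \cite{Tang}. The weight decomposition reduces its normalization to one formula.

\item (Section~\ref{sec:local}) We prove duality for objects on $(\PP^1)^d$ that are supported inside $\A^d$. This is a version of the argument with the class of the diagonal in \cite{Z2, LRZ}. Because of the support condition, an untwisted trace suffices.

\item (Section~\ref{sec:global}) We express duality as invertibility of an exchange map, as in \cite[\S2.4]{CD}. For objects with compact support this property is local on $X$. Finally, although $X$ is not locally isomorphic to affine space, $X\times\A^1$ is so along $X\times0$. This is enough to conclude.
\end{enumerate}

\subsection{Conventions}\label{sec:conv}

The field $K$ is complete for a non-trivial non-archimedean absolute value. A \emph{space} is a good, separated, strictly $K$-analytic space in the sense of \cite{Ber}. It is locally compact and Hausdorff, and open coverings refer to this topology. \'Etale and smooth morphisms are those of \cite{Ber}. Affinoid and partially proper rigid spaces define spaces. Under this correspondence, smooth partially proper morphisms become smooth and proper morphisms stay proper; see \cite[Appendix A]{Z1}.

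We write $\A^n$, $\PP^n$, $\Gm$ for the analytic spaces. Projective bundles classify lines, so $V$ is the complement of $\PP(V)$ in $\PP(V\oplus\cO)$. All sites are made small by fixing a large cut-off cardinal as in \cite[\S4]{Sch2}.

Categories are $\infty$-categories. We write $\uHom$ for internal Hom and $\Hom$ for the group of homotopy classes. Equality of morphisms means equality of homotopy classes.

\section{Coefficient Systems}\label{sec:coeff}

\subsection{The axioms}

We isolate the properties shared by $\MS$ and by $\PP^1$-local $v$-sheaves.

\begin{defn}
A \emph{coefficient system} is a contravariant functor $S\mapsto\D(S)$, $f\mapsto f^*$, from spaces to presentably symmetric monoidal stable categories, such that:
\begin{enumerate}
\item[(D1)] for smooth $f\colon X\to S$, the functor $f^*$ has a left adjoint $f_\sharp$, which commutes with base change and satisfies the projection formula; we put $M_S(X)=f_\sharp\one$;
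\item[(D2)] for every open covering, the restriction functors are jointly conservative (in particular, $\D(\emptyset)=0$);
\item[(D3)] the object $\T=\fib(M_K(\PP^1)\to\one)$ is invertible.
\end{enumerate}
\end{defn}

We use the following formal consequences without comment. The functor $M_S$ is symmetric monoidal; see \cite[\S3]{DG}, or note that this is clear in our examples. Smooth pullback commutes with internal Hom and with the right adjoints $g_*$. For smooth $f$ we have $f_*f^*\simeq\uHom(M_S(X),-)$. Objects of $\D(K)$ are regarded in any $\D(S)$ by pullback.

For any morphism $g\colon W\to Y$ and $H\in\D(Y)$, put $H^W=g_*g^*H$. For a $Y$-morphism $W'\to W$, put $H^{(W,W')}=\fib(H^W\to H^{W'})$. Similarly, $M(W,W')=\cofib(M(W')\to M(W))$ for smooth $W$ and $W'$.

We say that $F\in\D(Y)$ is \emph{supported on} a closed subset $Z$ if it vanishes on $Y\sm Z$. If $j\colon U\to Y$ is an open neighborhood of $Z$, then (D2) gives
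\begin{equation}\label{eq:support}
j_\sharp j^*F\xr{\sim}F\xr{\sim}j_*j^*F .
\end{equation}
Likewise, (D1) and (D2) show that $M_S$ sends \v{C}ech nerves of open coverings to colimit diagrams. In particular, $M_S(Y,Y\sm Z)$ depends only on a neighborhood of $Z$.

A \emph{smooth pair over $S$} is a closed immersion $Z\to Y$ of smooth $S$-spaces. We denote its normal bundle by $N$ and the blow-up by $\widetilde Y$. Its \emph{blow-up square} is
\[
\begin{array}{ccc}
\PP(N)&\longrightarrow&\widetilde Y\\
\downarrow&&\downarrow\\
Z&\longrightarrow&Y.
\end{array}
\]

\begin{defn}
A coefficient system has \emph{blow-up descent} if, for every smooth pair over $S$ and every $H\in\D(Y)$ pulled back from $S$, the functor $W\mapsto H^W$ sends the blow-up square to a cartesian square in $\D(Y)$.
\end{defn}

\begin{lemma}\label{lem:MS}
$\MS$ is a coefficient system. The category $\MS(Y)$ is generated under colimits and shifts by the objects $M_Y(W)\otimes\T^{\otimes n}$, with $W$ smooth over $Y$ and $n\in\Z$.
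\end{lemma}
\begin{proof}
We use the universal property of inverting an object \cite[\S2.1]{Rob}. The listed objects generate a presentably symmetric monoidal subcategory which contains $\T^{-1}$ and the image of $\Sh(Y)$. Its inclusion therefore has a section, so it is all of $\MS(Y)$.

On $\Sh$, the functors $f^*$ and $f_\sharp$ extend base change along $f$ and composition with $f$, and (D1) can be checked on representable objects. The adjunction $f_\sharp\dashv f^*$ is then $\Sh(S)$-linear. Since $\MS(X)=\Sh(X)\otimes_{\Sh(S)}\MS(S)$, it induces an $\MS(S)$-linear adjunction, for which base change is checked on the generators. Finally, $\one$ is the colimit of $M$ applied to the \v{C}ech nerve of any open covering. Together with the projection formula, this gives (D2).
\end{proof}

\subsection{Weights}

For the rest of Section~\ref{sec:coeff}, $\D$ is any coefficient system. A $K$-point $a$ of a smooth space $W$ defines a class $[a]\in\Hom(\one,M(W))$.

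\begin{lemma}\label{lem:P1}
\begin{enumerate}
\item The automorphism $z\mapsto t^2z$ of $\PP^1$ over $\Gm$ induces the identity of $\T\in\D(\Gm)$.
\item We have $[0]=[1]$ in $\Hom(\one,M(\PP^1))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\T$ is invertible, its automorphism group in the homotopy category of any $\D(S)$ is abelian. So commutators of automorphisms of $\PP^1_S$ act trivially on $\T$. The map $z\mapsto t^2z$ is the commutator of $z\mapsto tz$ and $z\mapsto 1/z$. For $a\in K\sm\{0,1\}$, the map $z\mapsto z+1$ is the commutator of $z\mapsto az$ and $z\mapsto z+(a-1)^{-1}$. It sends the class $[0]-[\infty]$, which factors through $\T$, to $[1]-[\infty]$.
\end{proof}

A \emph{$\Gm^n$-object} is a module over the commutative algebra $M(\Gm^n)$. An example is $M_S(W)$, for a smooth $S$-space $W$ with an action. The commutative ring $\Lambda_n=\Hom(\one,M(\Gm^n))$ acts on all such objects by natural endomorphisms. We put $\Lambda=\Lambda_1$. The scaling action on $\PP^1$ gives four basic $\Gm$-objects:
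\[
\one,\qquad \T,\qquad I_+=M(\A^1,0),\qquad I_-=M(\PP^1\sm0,\infty).
\]
Both $\A^1$ and $\PP^1\sm0$ are monoids containing $\Gm$, and inversion exchanges them.

\begin{prop}\label{prop:weights}
There is a unique decomposition $1=\epsilon_++\epsilon_0+\epsilon_-$ into orthogonal idempotents of $\Lambda$ such that $\epsilon_\pm$ acts as the identity on $I_\pm$, and $\epsilon_0$ acts as the identity on $\one$ and $\T$. Write $A=A_+\oplus A_0\oplus A_-$ for the resulting splitting of a $\Gm$-object.
\begin{enumerate}
\item If the action is trivial, then $A=A_0$.
\item If the action extends to $\A^1$ and $[0]$ acts as zero, then $A=A_+$. If it extends to $\PP^1\sm0$ and $[\infty]$ acts as zero, then $A=A_-$.
\item Let $A$ be a $\Gm^n$-object such that $A_-=0$ for each of the $n$ factors. Then $A_-=0$ for the diagonal $\Gm$, and the projector onto $A_0$ for the diagonal is the product of the corresponding projectors for the factors. The same holds with $+$ in place of $-$.
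\end{enumerate}
\end{prop}

We call $A$ \emph{positive}, \emph{of weight zero}, or \emph{negative} if it equals $A_+$, $A_0$, or $A_-$.

\begin{proof}
{\it Step 1. A nilpotence criterion.} There is an equivariant cofiber sequence
\begin{equation}\label{eq:MV}
M(\Gm)\to M(\A^1)\oplus M(\PP^1\sm0)\to M(\PP^1).
\end{equation}
Hence $M(\Gm^n)$, as a module over itself, is a finite iterated extension of shifts of objects $B_1\otimes\dots\otimes B_n$ with each $B_i$ basic. By the long exact sequences for $\Hom(\one,-)$, an element of $\Lambda_n$ that acts as zero on all these objects is nilpotent. Two idempotents with nilpotent difference are equal, so uniqueness follows.

{\it Step 2. Construction.} By \eqref{eq:MV} and Lemma~\ref{lem:P1}(2), there is $x\in\Lambda$ whose image in $\Hom(\one,M(\A^1))$ is $[1]-[0]$ and whose image in $\Hom(\one,M(\PP^1\sm0))$ is $0$. Let $e_\pm\in\Lambda$ be the image of $x$ under $t\mapsto t^{\pm2}$. Squaring extends to both monoids and fixes $0$ and $1$, so $e_+$ has the same two images as $x$. Therefore $(e_+,e_-)$ acts as $(1,0)$ in the first situation of (2), and as $(0,1)$ in the second.

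Suppose that the action map $M(\Gm)\otimes A\to A$ becomes equal to the projection after precomposition with squaring. Then $e_\pm$ act through the image of $x$ in $\Hom(\one,\one)$, which is zero. This applies to trivial actions, and to $\T$ by Lemma~\ref{lem:P1}(1).

By Step~1, the elements $e_\pm(1-e_\pm)$ and $e_+e_-$ are nilpotent. Let $\epsilon_\pm$ be the unique idempotents congruent to $e_\pm$ modulo nilpotents. They are orthogonal, and we put $\epsilon_0=1-\epsilon_+-\epsilon_-$. Whenever $e_\pm$ acts as $0$ or $1$, so does $\epsilon_\pm$. This proves existence, (1) and (2).

{\it Step 3. Proof of (3).} Use superscripts $i$ and $\delta$ for the images in $\Lambda_n$ under the $i$-th inclusion and the diagonal. Put $\eta=\prod_i(1-\epsilon^i_-)$. We must show that $\eta\epsilon^\delta_-=0$ and $\eta\epsilon_0^\delta=\prod_i\epsilon^i_0$. These are equalities of idempotents, so by Step~1 we may check them on $B_1\otimes\dots\otimes B_n$. If some $B_i$ is $I_-$, all terms act as zero.

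Otherwise, by Lemma~\ref{lem:P1}(1), the squared diagonal action agrees with the squared action on the factors $I_+$ alone. So $(e^\delta_+,e^\delta_-)$ acts as $(1,0)$ if some $B_i$ is $I_+$, and as $(0,0)$ if none is. Both equalities follow. The other sign is obtained by inversion.
\end{proof}

\begin{rmk}\label{rmk:split}
Let $\Gm$ act on a $Y$-space $W$ over $Y$, where $W$ need not be smooth over $Y$. Then $y\in\Lambda$ acts on $H^W$ by
\[
H^W\to H^{\Gm\times W}\simeq\uHom(M(\Gm),H^W)\xr{y^*}H^W .
\]
This is an action of the ring $\Lambda$ on the functor $(W,H)\mapsto H^W$, so that functor also splits into three summands. In particular, passing to a summand preserves fiber sequences that come from equivariant diagrams. It also commutes with pushforward and with smooth pullback.
\end{rmk}

\subsection{Blow-ups}

We now apply Proposition~\ref{prop:weights} to the torus action on projective space.

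\begin{prop}\label{prop:blowup}
\begin{enumerate}
\item For the action extending scaling on $\A^n$, the object $M(\PP^n)$ has weight zero.
\item The functor $M_S$ sends the blow-up square of a smooth pair over $S$ to a pushout.
\item The coefficient system $\MS$ has blow-up descent.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Q(Y,Z)$ be the total cofiber of $M_S$ applied to the blow-up square. It vanishes if $Z$ is empty, and it satisfies descent for open coverings of $Y$. So it depends only on a neighborhood of $Z$.

{\it Step 1. The origin of $\A^n$.} Put $Q=Q(\A^n,0)\simeq Q(\PP^n,0)$. The monoid $\A^1$ acts on the blow-up square of $(\A^n,0)$. Its element $0$ maps the right column into the left column, and so acts as zero on $Q$. Thus $Q$ is positive.

The blow-up of $\PP^n$ at $0$ is a $\PP^1$-bundle over $\PP^{n-1}$. Over the standard charts it is trivial, with $\Gm$ scaling the fibers. So $M$ of this blow-up has weight zero. The action on the left column of the square is trivial. We conclude that $M(\PP^n)_-=0$ and $M(\PP^n)_+\simeq Q$.

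Now let $\Gm^{n+1}$ act on $\PP^n$ by $[t_0^{-1}x_0:\dots:t_n^{-1}x_n]$. Each factor acts by scaling on one standard chart, so $M(\PP^n)$ has no negative part for any factor. The diagonal acts trivially. By Proposition~\ref{prop:weights}(3), $M(\PP^n)$ has weight zero for each factor. This proves (1), and shows that $Q=0$.

{\it Step 2. Proof of (2).} By descent and Lemma~\ref{lem:local}(2), we may assume that $Z$ is empty, or that a neighborhood of $Z$ in $Y$ is isomorphic to a neighborhood of $Z\times0$ in $Z\times\A^n$. (Both conditions pass to open subsets.) In the second case $Q(Y,Z)\simeq M_S(Z)\otimes Q=0$.

{\it Step 3. Proof of (3).} Let $H$ be the pullback of $G\in\MS(S)$, and let $J\in\MS(Y)$ be the total fiber of the square in question. Let $W\to Y$ be smooth. Blowing up commutes with smooth base change, so the pushforward of $J|_W$ to $S$ is $\uHom(Q(W,Z\times_YW),G)$. This vanishes by (2). Hence $J$ receives no non-zero map from a shift of a generator in Lemma~\ref{lem:MS}, and $J=0$.
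\end{proof}

\subsection{Thom objects}

Recall that $\Th(V)=M_S(\PP(V\oplus\cO),\PP(V))$. We compare it with a power of $\T$ using two compactifications of $\A^d$. Put $P=(\PP^1)^d$, and let
\[
c\colon\T^{\otimes d}\to M(P)
\]
be the tensor power of $\T\to M(\PP^1)$. The object $L=M(\A^d,\A^d\sm0)$ is identified with both $M(\PP^d,\PP^d\sm0)$ and $M(P,P\sm0)$. So we have maps
\[
a\colon\Th(\cO^d)=M(\PP^d,\PP^{d-1})\to L,\qquad b\colon\T^{\otimes d}\xr{c}M(P)\to L .
\]

\begin{lemma}\label{lem:thom}
There is an isomorphism $\theta\colon\T^{\otimes d}\to\Th(\cO^d)$ with $a\theta=b$. For any vector bundle $V$, the object $\Th(V)$ is invertible and has weight zero for scaling.
\end{lemma}
\begin{proof}
We show that $a$ and $b$ both identify their source with $L_0$. The source of $a$ has weight zero by Proposition~\ref{prop:blowup}(1). Its fiber $M(\PP^d\sm0,\PP^{d-1})$ is negative by Proposition~\ref{prop:weights}(2). This settles $a$, and also $b$ when $d=1$.

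In general, cover $P\sm0$ by the open sets $\{z_i\ne0\}$. Descent identifies $b$ with the $d$-th tensor power of the map $b$ for $d=1$, and Proposition~\ref{prop:weights}(3) applies. The assertions about $V$ are local by (D2), so they follow.
\end{proof}

We write $\Sigma^{V}=\Th(V)\otimes-$ and $\Sigma^{-V}=\uHom(\Th(V),-)$, and we put $\Sigma^{-d}=\uHom(\T^{\otimes d},-)$.

\section{The Gysin Map}\label{sec:gysin}

From here to the end of Section~\ref{sec:main}, $\D$ is a coefficient system with blow-up descent.

\subsection{Construction}

The idea is that the cohomology of the deformation to the normal cone differs from that of the Thom object by a positive term, which splits off canonically.

Let $i\colon Z\to Y$ be a closed immersion. Call $H\in\D(Y)$ \emph{transversal} to $i$ if $H\simeq q^*G$ for some smooth $q\colon Y\to S$ such that $qi$ is smooth.

\begin{construction}\label{con:gysin}
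Let $H$ be transversal to $i$, and let $B$ be the blow-up of $Y\times\A^1$ along $Z\times0$. Its exceptional divisor is $E=\PP(N\oplus\cO)$. The strict transform of $Y\times0$ is $\widetilde Y$, and $E\cap\widetilde Y=\PP(N)$.

The blow-up square of $(Y,Z)$ maps to that of $(Y\times\A^1,Z\times0)$. The functor $W\mapsto H^W$ makes both squares cartesian. Taking fibers, we get a fiber sequence
\begin{equation}\label{eq:gysin}
H^{(Y\times\A^1,Y\times0)}\to H^{(B,\widetilde Y)}\to H^{(E,\PP(N))}=i_*\Sigma^{-N}i^*H .
\end{equation}
The scaling action on $\A^1$ induces an action on the whole diagram over $Y$. The first term of \eqref{eq:gysin} is $\uHom(I_+,H)$, so it is positive. The action on $E$ is inverse to scaling, so the last term has weight zero by Lemma~\ref{lem:thom}. Hence the last term is identified with the weight zero summand of the middle term. We define the \emph{Gysin map} as
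\[
\gamma_i\colon i_*\Sigma^{-N}i^*H\simeq\big(H^{(B,\widetilde Y)}\big)_0\to H^{(B,\widetilde Y)}\to H^{Y\times1}=H .
\]
\end{construction}

The morphism $q$ was used only to know that \eqref{eq:gysin} is a fiber sequence. So $\gamma_i$ is independent of $q$ and $G$, and it is a natural transformation on the full subcategory of transversal objects. By Remark~\ref{rmk:split}, it commutes with smooth base change on $Y$.

\subsection{Normalization}

Let $q\colon Y\to S$ be smooth with a section $s$, and let $H=q^*G$. Then $\gamma_s$ is a map $s_*\Sigma^{-N}G\to q^*G$. Its source vanishes on $Y\sm s(S)$. So, for any $Y'\to Y\sm s(S)$, it lifts uniquely to $H^{(Y,Y')}$. Applying $q_*$ to the lift, we get
\[
\gamma_{Y,Y'}\colon\Sigma^{-N}G\to G^{(Y,Y')} .
\]

\begin{lemma}\label{lem:norm}
Let $Y=\PP^d_S$, $Y'=\PP^{d-1}_S$, and let $s$ be the zero section. Then $\gamma_{Y,Y'}$ is the identity of $\Sigma^{-N}G=G^{(Y,Y')}$.
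\end{lemma}
\begin{proof}
Let $J$ be the fiber of $H^{(B,\widetilde Y)}\to H^{(Y'\times\A^1,Y'\times0)}$. The target here is positive, so restriction to $E$ still identifies $J_0$ with $s_*\Sigma^{-N}G$. Restriction to $Y\times1$ gives a map $J\to H^{(Y,Y')}$, and on $J_0$ this map is the lift of $\gamma_s$.

Write points of $Y$ as $[x:x_0]$, with $Y'=\{x_0=0\}$. The formula
\[
r([x:x_0],t)=[x:tx_0]
\]
defines an equivariant $S$-morphism $r\colon B\to E$. It sends $\widetilde Y$ and $Y'\times\A^1$ into $\PP(N)$, so it induces an equivariant map $r^*\colon\Sigma^{-N}G\to q_*J$. Since $r$ is the identity on $E$, the map $r^*$ is the inclusion of the weight zero summand. Since $r$ restricts on $Y\times1$ to the tautological identification $Y=E$, the claim follows.
\end{proof}

Let $\pi\colon P_S\to S$ be the projection. The map $c$ induces
\[
c^*\colon\pi_*\pi^*G=\uHom(M(P),G)\to\Sigma^{-d}G .
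\]
This is the only trace map that we need to construct by hand.

\begin{cor}\label{cor:norm}
Let $s$ be a section of $\pi$ with values in $\A^d_S$. For every $G\in\D(S)$, the composition $c^*\circ\pi_*\gamma_s\colon\Sigma^{-N}G\to\Sigma^{-d}G$ is an isomorphism.
\end{cor}
\begin{proof}
Translation by $s$ is a product of automorphisms of $\PP^1_S$. It therefore changes $c$ only by an automorphism of $\T^{\otimes d}$, and we may assume that $s=0$.

The Gysin map commutes with restriction to open subsets. So the map $\gamma_{Y,Y\sm0}\colon\Sigma^{-N}G\to\uHom(L,G)$ is the same for $Y=\A^d_S$, $\PP^d_S$ and $P_S$. Its composition with $a^*$ is the identity by Lemma~\ref{lem:norm}. Its composition with $b^*$ is the map in the statement. By Lemma~\ref{lem:thom}, that map is $\theta^*$.
\end{proof}

\section{Local Duality}\label{sec:local}

\subsection{Duality on affine space}

We keep the notation $\pi\colon P_S\to S$, with $P=(\PP^1)^d$.

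\begin{thm}\label{thm:local}
Let $F\in\D(P_S)$ be supported on a closed subset of $P_S$ contained in $\A^d_S$. For every $G\in\D(S)$, the map
\[
\Phi\colon\Hom(F,\pi^*G)\to\Hom(\pi_*F,\Sigma^{-d}G),\qquad\varphi\mapsto c^*\circ\pi_*\varphi,
\]
is bijective.
\end{thm}
\begin{proof}
Let $\Delta\colon P_S\to P_S\times_SP_S$ be the diagonal, with normal bundle $N$. For any $F'\in\D(P_S)$, the object $\pr_1^*F'$ is transversal to $\Delta$. Pushing $\gamma_\Delta\colon\Delta_*\Sigma^{-N}F'\to\pr_1^*F'$ forward along the two projections, we obtain natural maps
\begin{align*}
u_{F'}&\colon\Sigma^{-N}F'\to\pr_{2*}\pr_1^*F'\simeq\pi^*\pi_*F',\\
v_{F'}&\colon\Sigma^{-N}F'\to\pr_{1*}\pr_1^*F'\xr{c^*}\Sigma^{-d}F'.
\end{align*}
Define
\[
\Psi\colon\Hom(\pi_*F,\Sigma^{-d}G)\to\Hom(\Sigma^{-N}F,\pi^*\Sigma^{-d}G),\qquad\psi\mapsto\pi^*\psi\circ u_F .
\]
It suffices to show that $\Psi\Phi$ is bijective and $\Psi$ is injective.

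{\it Step 1. $\Psi\Phi$ is bijective.} By naturality of $u$, we have
\[
\Psi\Phi(\varphi)=w\circ\Sigma^{-N}\varphi,\qquad w=\pi^*(c^*)\circ u_{\pi^*G}.
\]
Under the identification $\pr_1^*\pi^*G\simeq\pr_2^*\pi^*G$, the map $w$ is $c^*\circ\pr_{2*}\gamma_\Delta$. Corollary~\ref{cor:norm}, for $\Delta$ viewed as a section of $\pr_2$, shows that $w$ is an isomorphism over $\A^d_S$. By \eqref{eq:support}, maps out of $\Sigma^{-N}F$ can be computed after restriction to $\A^d_S$. So composition with $w$ is a bijection.

{\it Step 2. $\Psi$ is injective.} Corollary~\ref{cor:norm}, for $\Delta$ viewed as a section of $\pr_1$, shows that $v_F$ is an isomorphism over $\A^d_S$. Its source and target vanish off the support of $F$. So $v_F$ is an isomorphism by (D2). The composite
\[
\pi_*\pi^*\pi_*F\simeq\pi_*\pr_{2*}\pr_1^*F\simeq\pi_*\pr_{1*}\pr_1^*F
\]
is the standard isomorphism $\uHom(A,\pi_*F)\simeq\pi_*\uHom(A,F)$ for $A=M(P)$. That isomorphism is natural in $A\in\D(K)$, so it commutes with $c^*$. Therefore $c^*\circ\pi_*u_F=\pi_*v_F$, and
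\[
c^*\circ\pi_*\Psi(\psi)=\Sigma^{-d}\psi\circ c^*\circ\pi_*u_F=\Sigma^{-d}\psi\circ\pi_*v_F .
\]
Thus $\Psi(\psi)$ determines $\psi$.
\end{proof}

\subsection{Purity}

The next statement will identify the dualizing object.

\begin{thm}\label{thm:purity}
Let $q\colon Y\to S$ be smooth, and let $s$ be a section with normal bundle $N$. For every $G\in\D(S)$, the map $q_\sharp s_*\Sigma^{-N}G\to G$ adjoint to $\gamma_s$ is an isomorphism. Hence $q_\sharp s_*\simeq\Sigma^N$.
\end{thm}
\begin{proof}
The claim is local on $S$. By \eqref{eq:support}, it does not change if we replace $Y$ by a neighborhood of $s(S)$. By Lemma~\ref{lem:local}(2), we may then assume that $q=\pi$ and $s=0$.

We must show that, for every $G'\in\D(S)$, the map
\[
\Hom(G,G')\to\Hom(s_*\Sigma^{-N}G,\pi^*G'),\qquad\psi\mapsto\pi^*\psi\circ\gamma_s,
\]
is bijective. Its composition with the bijection $\Phi$ of Theorem~\ref{thm:local} sends $\psi$ to $\Sigma^{-d}\psi\circ(c^*\circ\pi_*\gamma_s)$. This is a bijection by Corollary~\ref{cor:norm}.
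\end{proof}

\section{Global Duality}\label{sec:global}

\subsection{The exchange map}

We convert Theorem~\ref{thm:local} into a statement that mentions no trace map, and can therefore be checked in charts.

Let $f\colon X\to S$ and $g\colon S'\to S$ be smooth, and let $A\in\D(S)$. A prime denotes base change along $g$. For an $S$-space $W$, let $g_W\colon W'\to W$ be the projection, and put
\[
\lambda_W=A|_W\otimes g_{W\sharp}(-)\colon\D(W')\to\D(W).
\]
By (D1) we have $f^*\lambda_S\simeq\lambda_Xf'^*$. The \emph{exchange map}
\[
\Ex_f\colon\lambda_Sf'_*\to f_*\lambda_X
\]
is adjoint to $f^*\lambda_Sf'_*\simeq\lambda_Xf'^*f'_*\to\lambda_X$. For smooth $h\colon W\to X$, pasting of adjoint squares gives
\begin{equation}\label{eq:comp}
\Ex_{fh}(F)=f_*\Ex_h(F)\circ\Ex_f(h'_*F).
\end{equation}

\begin{thm}\label{thm:exchange}
Let $Z\subset X$ be compact, and let $F\in\D(X')$ be supported on the preimage $Z'$ of $Z$. Then $\Ex_f(F)$ is an isomorphism.
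\end{thm}
\begin{proof}
Note that $\lambda_XF$ is supported on $Z$, and $f'_*F$ is supported on $f(Z)'$.

{\it Step 1. $f$ is an open immersion.} The map is an isomorphism over $X$, since $f^*f_*\simeq\id$ and $f'^*f'_*\simeq\id$. Both sides vanish on $S\sm Z$. Now use (D2).

{\it Step 2. $f=\pi$ and $Z\subset\A^d_S$.} The right adjoint of $\lambda_W$ is $\rho_W=g_W^*\uHom(A|_W,-)$. We have $\rho_S\pi_*\simeq\pi'_*\rho_X$ and, since $\pi$ is smooth, $\pi'^*\rho_S\simeq\rho_X\pi^*$. Applying Theorem~\ref{thm:local} over $S$ and over $S'$, we get bijections
\begin{align*}
\Hom(\pi_*\lambda_XF,\Sigma^{-d}G)&\simeq\Hom(\lambda_XF,\pi^*G)\simeq\Hom(F,\pi'^*\rho_SG)\\
&\simeq\Hom(\pi'_*F,\Sigma^{-d}\rho_SG)\simeq\Hom(\lambda_S\pi'_*F,\Sigma^{-d}G)
\end{align*}
for every $G\in\D(S)$. It remains to see that their composite is precomposition with $\Ex_\pi(F)$.

Let $\varphi\colon\lambda_XF\to\pi^*G$ have adjoint $\varphi^\flat\colon F\to\rho_X\pi^*G$. Under $\lambda_S\dashv\rho_S$, the map $\Ex_\pi(F)$ corresponds to $\pi'_*F\to\pi'_*\rho_X\lambda_XF\simeq\rho_S\pi_*\lambda_XF$. So $c^*\circ\pi_*\varphi\circ\Ex_\pi(F)$ corresponds to
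\[
\pi'_*F\xr{\pi'_*\varphi^\flat}\pi'_*\pi'^*\rho_SG\simeq\rho_S\pi_*\pi^*G\xr{\rho_S(c^*)}\rho_S\Sigma^{-d}G .
\]
The middle isomorphism is the case $B=M(P)$ of $\uHom(B,\rho_SG)\simeq\rho_S\uHom(B,G)$, which is natural in $B\in\D(K)$. Hence the composite is $c^*\circ\pi'_*\varphi^\flat$, as required.

By Steps 1 and 2 and \eqref{eq:comp}, the theorem holds whenever $X$ is $S$-isomorphic to an open subset of an affine space over $S$.

{\it Step 3. The claim is local on $Z$.} Let $V_1,\dots,V_m$ be open subsets of $X$ that cover $Z$. For non-empty $I\subset\{1,\dots,m\}$, let $j_I$ be the inclusion of $\bigcap_{i\in I}V_i'$. Then $F$ is the finite colimit of the objects $j_{I\sharp}j_I^*F$, as one checks on each $V_i'$ and on $X'\sm Z'$. For $i\in I$, the object $j_{I\sharp}j_I^*F$ is supported on $(Z\cap\overline V_i)'$. Both sides of $\Ex_f$ are exact functors. So it suffices to treat the compact sets $Z\cap\overline V_i$.

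{\it Step 4. The general case.} By Step~3 and Lemma~\ref{lem:local}(1), we may assume that $Z\times0$ lies in an open subset $U\subset X\times\A^1$ which is $S$-isomorphic to an open subset of $\A^{d+1}_S$. Let $h\colon U\to X$ be the projection. The theorem is already known for $fh$. It is also known for $h$, because $U$ is open in $\A^1_X$.

Push $F$ forward along the zero section of $X'\times\A^1$, and let $\widetilde F$ be the restriction of the result to $U'$. Then $\widetilde F$ is supported on $Z'\times0$, and $h'_*\widetilde F\simeq F$ by \eqref{eq:support}. Formula \eqref{eq:comp} for $\widetilde F$ shows that $\Ex_f(F)$ is an isomorphism.
\end{proof}

\subsection{Universal Poincar\'e Duality}\label{sec:main}

Let $f\colon X\to S$ be smooth. For compact $Z\subset X$, put $\Gamma_ZF=F^{(X,X\sm Z)}$. This object is supported on $Z$, and it agrees with $F$ on the interior of $Z$. Since $X$ is locally compact, $\colim_Z\Gamma_ZF\simeq F$. The \emph{direct image with compact supports} is
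\begin{equation}\label{eq:shriek}
f_!F=\colim_{Z\text{ compact}}f_*\Gamma_ZF .
\end{equation}
Suppose that $f$ is proper. Over a relatively compact open subset of $S$, we then have $\Gamma_ZF\simeq F$ for all large $Z$. Hence $f_!\simeq f_*$.

\begin{thm}\label{thm:main}
Let $\D$ be $\MS$, or any other coefficient system with blow-up descent. Let $f\colon X\to S$ be smooth.
\begin{enumerate}
\item There is a canonical isomorphism of functors $f_\sharp\simeq f_!\Sigma^{T_f}$.
\item There is a natural trace map $\tr_f\colon f_!\Sigma^{T_f}f^*G\to G$ and a natural isomorphism
\[
f_*\uHom(F,\Sigma^{T_f}f^*G)\simeq\uHom(f_!F,G),
\]
which on global sections sends $\varphi$ to $\tr_f\circ f_!\varphi$.
\item If $f$ is proper and $F$ is dualizable, then $f_\sharp F$ is dualizable, with dual $f_\sharp\Sigma^{-T_f}F^\vee$.
\end{enumerate}
\end{thm}
\begin{proof}
Recall that $\MS$ has blow-up descent by Proposition~\ref{prop:blowup}(3).

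(1) Take $g=f$ and $A=\one$ in the exchange map, and let $\Delta\colon X\to X\times_SX$ be the diagonal. We obtain a natural transformation
\[
\alpha\colon f_\sharp F\simeq f_\sharp\pr_{2*}\Delta_*F\xr{\Ex_f}f_*\pr_{1\sharp}\Delta_*F\simeq f_*\Sigma^{T_f}F,
\]
where the last isomorphism is Theorem~\ref{thm:purity}. If $F$ is supported on a compact set $Z$, then $\Delta_*F$ is supported on $\pr_1^{-1}(Z)$. So $\alpha$ is an isomorphism for such $F$, by Theorem~\ref{thm:exchange}. For general $F$, apply this to $\Gamma_ZF$ and take the colimit over $Z$. This is allowed because $f_\sharp$ preserves colimits and $\Sigma^{T_f}$ commutes with $\Gamma_Z$.

(2) By (1), the functor $f_!\simeq f_\sharp\Sigma^{-T_f}$ is left adjoint to $\Sigma^{T_f}f^*$. Let $\tr_f$ be the counit. The internal form of the adjunction follows from the projection formula for $f_\sharp$.

(3) Theorem~\ref{thm:exchange} with $g=\id$ says that $A\otimes f_*F_1\to f_*(f^*A\otimes F_1)$ is an isomorphism when $F_1$ has compact support. As $f$ is proper, any $F_1$ agrees locally on $S$ with some $\Gamma_ZF_1$. So the map is always an isomorphism. For $F_1=F^\vee$ it is the canonical map
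\[
A\otimes\uHom(f_\sharp F,\one)\to\uHom(f_\sharp F,A).
\]
Hence $f_\sharp F$ is dualizable. Its dual is $f_*F^\vee$, which is $f_\sharp\Sigma^{-T_f}F^\vee$ by (1).
\end{proof}

\subsection{Poincar\'e Duality for $v$-sheaves}

From now on, $K$ has mixed characteristic $(0,p)$ and all functors are derived. We view spaces as diamonds \cite{Sch2}, through their associated adic spaces.

Let $\cA$ be a hypercomplete sheaf of $\mathbf E_\infty$-rings on the $v$-site of $K$. Let $\cV(Y)$ be the category of $\cA$-modules in hypercomplete sheaves of spectra on $Y_v$. For discrete $\cA$, this is the derived category of $\cA$-modules. Since $Y_v$ is a slice of the $v$-site of $K$, the categories $\cV(Y)$ satisfy (D2), and they satisfy (D1) for all morphisms. For $\pi\colon\PP^1_Y\to Y$, put
\[
\Omega F=\uHom(\T,F)\simeq\cofib(F\to\pi_*\pi^*F).
\]

\begin{defn}
Suppose that the $\cA$-module $\Omega\cA$ is invertible. An object $F\in\cV(Y)$ is \emph{$\PP^1$-local} if $\Omega\cA\otimes F\to\Omega F$ is an isomorphism. These objects form a full subcategory $\D_\cA(Y)$.
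\end{defn}

\begin{lemma}\label{lem:v}
$\D_\cA$ is a coefficient system with blow-up descent. Its functors $g^*$, $g_*$ and $\uHom$ are the restrictions of those of $\cV$.
\end{lemma}
\begin{proof}
{\it Step 1. The axioms.} Let $\iota\colon\T\to(\Omega\cA)^{-1}$ be the map to the double dual. An object $F$ is $\PP^1$-local exactly when $\uHom(\iota,F)$ is an isomorphism, that is, when $F$ is local for all maps $\iota\otimes A$. It suffices to let $A$ run through a set of generators. So $\D_\cA(Y)$ is an accessible symmetric monoidal localization of $\cV(Y)$, stable under $\uHom(A,-)$, in which $\T$ is invertible.

For any morphism $g$, the functors $g^*$ and $g_\sharp$ preserve maps of the form $\iota\otimes A$. Hence they descend to the localizations, and their right adjoints $g_*$ and $g^*$ preserve local objects. Axioms (D1) and (D2) are therefore inherited from $\cV$.

{\it Step 2. Blow-up descent.} It suffices to show that the blow-up square is a pushout of $v$-sheaves of anima. Put $D=\PP(N)$. The map $\widetilde Y\sqcup Z\to Y$ is quasi-compact and surjective, so it is a $v$-cover by \cite[Lemma 12.11]{Sch2}. We may thus check the claim after pullback to $Z$ and to $\widetilde Y$. Over $Z$, both horizontal maps become isomorphisms. Over $\widetilde Y$, we get the right square of
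\[
\begin{array}{ccccc}
D&\xr{\ \Delta\ }&D\times_ZD&\longrightarrow&D\\
\downarrow&&\downarrow&&\downarrow\\
\widetilde Y&\xr{\ \Delta\ }&\widetilde Y\times_Y\widetilde Y&\longrightarrow&\widetilde Y.
\end{array}
\]
The diagonal and $D\times_ZD$ are closed subspaces which cover $\widetilde Y\times_Y\widetilde Y$ and meet in $D$. So the left square is a pushout. The outer rectangle is one too, and hence so is the right square.
\end{proof}

For smooth $f\colon X\to S$, consider the module $\cA^{(\PP(T_f\oplus\cO),\PP(T_f))}=\Sigma^{-T_f}\cA$. By Lemma~\ref{lem:thom}, it is locally a tensor power of $\Omega\cA$. It is therefore invertible in $\cV(X)$, and we denote its inverse by $\cA^{T_f}$. We define $f_!\colon\cV(X)\to\cV(S)$ by \eqref{eq:shriek}, with the colimit taken in $\cV(S)$.

\begin{thm}\label{thm:v}
Suppose that $\Omega\cA$ is invertible. Let $f\colon X\to S$ be smooth, and let $F\in\cV(X)$ and $G\in\cV(S)$ be $\PP^1$-local. Then there is a trace map $\tr_f\colon f_!(\cA^{T_f}\otimes f^*G)\to G$ and a natural isomorphism
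\[
f_*\uHom_\cA(F,\cA^{T_f}\otimes f^*G)\simeq\uHom_\cA(f_!F,G),
\]
which on global sections sends $\varphi$ to $\tr_f\circ f_!\varphi$.
\end{thm}
\begin{proof}
Tensoring with an invertible module preserves $\PP^1$-local objects, so $\Sigma^{T_f}=\cA^{T_f}\otimes-$. The functor $f_!$ of $\D_\cA$ is the localization of the functor $f_!$ of $\cV$, and $\uHom(-,G)$ does not distinguish them. Now apply Theorem~\ref{thm:main}(2).
\end{proof}

\subsection{$p$-adic coefficients}

It remains to exhibit $\PP^1$-local sheaves. A topological group is identified with the $v$-sheaf of continuous maps to it.

\begin{lemma}\label{lem:examples}
Let $\cA$ be $\Z/p^n\Z$, $\Z_p$ or $\Q_p$. Then $\Omega\cA\simeq\cA(-1)[-2]$, and $\cA^{T_f}\simeq\cA(d)[2d]$ for $f$ of pure relative dimension $d$. Every $\cA$-local system is $\PP^1$-local. So is every $\Q_p$-module that is $v$-locally isomorphic to a $\Q_p$-Banach space.
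\end{lemma}
\begin{proof}
Let $q\colon\PP(V)\to Y$ be a projective bundle with $V$ of rank $r$. For a $\Z_p$-module $F$ on $Y_v$, the powers of $c_1(\cO(1))$ give a map
\[
\bigoplus_{i=0}^{r-1}F(-i)[-2i]\to q_*q^*F .
\]
We show that it is an isomorphism for the sheaves in the statement. This is a $v$-local question.

First let $F$ be constant and killed by a power of $p$. Then $v$-cohomology agrees with \'etale cohomology and is compatible with limits \cite[\S14]{Sch2}. So we may check the claim over geometric points $\operatorname{Spa}(C',C'^+)$. There, the comparison theorem for proper schemes and arbitrary torsion coefficients \cite[Theorem 3.7.2]{Hub} reduces it to the projective bundle formula for schemes.

The claim is stable under derived limits. Since $q$ is quasi-compact and quasi-separated, it is also stable under inverting $p$ on a sheaf. This covers $\Z_p$ and all Banach spaces. The formula for $\cA^{T_f}$ is the usual Thom isomorphism, obtained by comparing $\PP(T_f\oplus\cO)$ with $\PP(T_f)$.
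\end{proof}

Theorem~\ref{thm:v} and Lemma~\ref{lem:examples} prove Theorem~\ref{thm:intro-v}. We record the case of local systems.

\begin{cor}\label{cor:p-adic}
Let $\cA$ be $\Z/p^n\Z$, $\Z_p$ or $\Q_p$. Let $f\colon X\to S$ be smooth of pure relative dimension $d$, and let $\mathbf L$ be a locally free $\cA$-module of finite rank on $X_v$. Then
\[
f_*\mathbf L^\vee(d)[2d]\simeq\uHom_\cA(f_!\mathbf L,\cA).
\]
\end{cor}

\subsection{From $\F_p$ to the sphere}

Finally, let $K=C$ be algebraically closed, and let $f\colon X\to\operatorname{Spa}C$ be smooth and proper of pure dimension $d$. To pass from sheaves to groups, we use the following known fact.

\begin{enumerate}
\item[(F)] The groups $\mathrm H^i(X,\F_p)$ are finite and vanish for $i>2d$, and $f_*\F_p$ is the constant $v$-sheaf with value $\R\Gamma(X,\F_p)$.
\end{enumerate}

The first part is \cite[Theorem 1.1]{Sch1}. The second is checked over geometric points. There it follows from overconvergence \cite[Proposition 8.2.3]{Hub} and invariance under extension of $C$ \cite[Lemma 3.25]{BH}.

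\begin{rmk}
Take $\cA=F=G=\F_p$ in Theorem~\ref{thm:v}. By (F), its global sections say that cup product and $\tr_f$ identify $\mathrm H^{2d-i}(X,\F_p(d))$ with the dual of $\mathrm H^i(X,\F_p)$. In particular, $\mathrm H^{2d}$ is a line on each connected component, so Berkovich's trace gives a perfect pairing as well. This recovers Theorem~\ref{thm:source}.
\end{rmk}

Say that an $\Sp$-module $Q$ has \emph{finite type} if it is bounded below and each $\pi_iQ$ is a finitely generated $\Z_p$-module. Let $\widehat Q$ be the $p$-completion of the constant hypersheaf with value $Q$. The $v$-topos is replete, so hypersheaves on it are Postnikov complete \cite{MR}. Therefore
\begin{equation}\label{eq:hat}
\widehat Q\simeq\lim_{m,n}\,\underline{(\tau_{\le m}Q)/p^n}.
\end{equation}
Put $\cA=\widehat{\mathbf S}_p$. We write $\R\Gamma(X,\Sp)$ and $\R\Gamma(X,\Sp^{T_X})$ for the global sections of $\cA$ and of $\cA^{T_f}$. The first of these is the $p$-complete stable \'etale cohomotopy of $X$.

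\begin{thm}\label{thm:sphere}
The module $\Omega\cA$ is invertible, so $\cA^{T_f}$ is defined. The $\Sp$-module $\R\Gamma(X,\Sp)$ is perfect, and the pairing
\[
\R\Gamma(X,\Sp)\otimes_{\Sp}\R\Gamma(X,\Sp^{T_X})\xr{\ \cup\ }\R\Gamma(X,\Sp^{T_X})\xr{\tr_f}\Sp
\]
is perfect.
\end{thm}
\begin{proof}
Put $\Pi=\R\Gamma(X,\Sp)$.

{\it Step 1. $\Pi$ is perfect.} If $Q$ has finite type and is $k$-connective, then $\R\Gamma(X,\widehat Q)$ is $(k-2d-1)$-connective, by (F) and \eqref{eq:hat}. In particular, $\Pi$ is bounded below. The natural map $\Pi\otimes_{\Sp}Q\to\R\Gamma(X,\widehat Q)$ is an isomorphism for perfect $Q$. Any $Q$ of finite type receives maps from perfect modules with arbitrarily connective cofiber, so the map is an isomorphism for all such $Q$. Hence $\Pi\otimes_{\Sp}\F_p\simeq\R\Gamma(X,\F_p)$ has finite total dimension. A bounded below $p$-complete module with this property is perfect.

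{\it Step 2. $f_*\cA\simeq\Pi\otimes_{\Sp}\cA$.} The natural map $\Pi\otimes_{\Sp}\widehat Q\to f_*\widehat Q$ is an isomorphism for $Q=\F_p$, by (F) and Step~1. By d\'evissage, it is one for $Q=(\tau_{\le m}\Sp)/p^n$. Since $\Pi$ is perfect, we may pass to the limit \eqref{eq:hat}.

{\it Step 3. Conclusion.} Apply Steps 1 and 2 to $\PP^1$. They show that $\Omega\cA$ comes from a perfect $\Sp$-module whose reduction to $\F_p$ is $\F_p[-2]$. Hence $\Omega\cA\simeq\cA[-2]$. Now Theorem~\ref{thm:v} with $F=G=\cA$, together with Step~2, shows that the pairing identifies $\R\Gamma(X,\Sp^{T_X})$ with
\[
\R\Hom_\cA(\Pi\otimes_{\Sp}\cA,\cA)\simeq\R\Hom_{\Sp}(\Pi,\Sp).
\]
As $\Pi$ is perfect, the pairing is perfect.
\end{proof}

\appendix

\section{Local Structure of Smooth Morphisms}

We use two facts from \cite{Ber}. First, on a smooth $S$-space, functions whose differentials form a basis of the relative cotangent space at a point define an \'etale morphism to affine space near that point \cite[\S3.5]{Ber}. Second, finite \'etale covers of the germ at a point $y$ are equivalent to finite \'etale algebras over the completed residue field $\mathcal H(y)$ \cite[Theorem 3.4.1]{Ber}. In particular, an \'etale morphism is a local isomorphism at every point where it induces an isomorphism of completed residue fields.

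\begin{lemmaA}\label{lem:local}
\begin{enumerate}
\item Let $X\to S$ be smooth of relative dimension $d$ at $x$. Then an open neighborhood of $(x,0)$ in $X\times\A^1$ is $S$-isomorphic to an open subset of $\A^{d+1}_S$.
\item Let $Z\to Y$ be a smooth pair over $S$, of codimension $n$ at $z\in Z$. Then, near $z$, the pair $(Y,Z)$ is $S$-isomorphic to $(Z\times\A^n,Z\times0)$.
\end{enumerate}
\end{lemmaA}
\begin{proof}
(1) After shrinking $X$, choose an \'etale $S$-morphism $g\colon X\to\A^d_S$. The extension $\mathcal H(x)/\mathcal H(g(x))$ is finite and separable, so its primitive elements form a non-empty open subset of $\mathcal H(x)$. The image of $\cO_{X,x}$ is dense in $\mathcal H(x)$. Hence there is a function $h$ near $x$ whose value at $x$ is a primitive element. The morphism
\[
X\times\A^1\to\A^{d+1}_S,\qquad(u,t)\mapsto\big(g(u),\,t+h(u)\big),
\]
is the composition of an automorphism with $g\times\id$, so it is \'etale. By the choice of $h$, it induces an isomorphism of completed residue fields at $(x,0)$.

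(2) After shrinking $Y$, choose an \'etale $S$-morphism $Y\to\A^{m+n}_S$ such that $Z$ is the preimage of $\A^m_S\times0$. Then $Z\times\A^n$ is also \'etale over $\A^{m+n}_S$. Let $W$ be the fiber product of these two \'etale morphisms. The subspaces $Z\subset Y$ and $Z\times0\subset Z\times\A^n$ have the same preimage in $W$. The diagonal morphism $Z\to W$ sends $z$ to a point with completed residue field $\mathcal H(z)$. At that point, both projections from $W$ are local isomorphisms.
\end{proof}

\end{document}
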